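\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\D{\mathbb D}
\newcommand\cD{\overline{\mathbb D}}
\newcommand\T{\mathbb T}
\newcommand\N{\mathbb N}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Fcal{\mathcal F}
\newcommand\Hcal{\mathcal H}
\newcommand\Lcal{\mathcal L}
\newcommand\Ocal{\mathcal O}
\newcommand\Pcal{\mathcal P}
\newcommand\Scal{\mathcal S}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\ddb{i\partial\bar\partial}
\DeclareMathOperator\Det{Det}
\DeclareMathOperator\tr{tr}
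\DeclareMathOperator\supp{supp}

\begin{document}
\title{An Oka principle for holomorphic discs in special manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Zariski dense holomorphic disc in the base of a projective Calabi--Yau fibration lifts to the total space as soon as it lifts locally, and that finitely many jets of the lift can be prescribed. The fibres may be singular orbifolds of Calabi--Yau or Fano type. The minimal model program then extends this principle to fibrations whose fibres are special in the sense of Campana. It follows that maps from compact bordered Riemann surfaces to a special projective manifold satisfy jet interpolation on finite sets. In particular, the Kobayashi pseudometric of such a manifold vanishes identically, as conjectured by Campana. The results on special manifolds use the existence of good minimal models, which is classical up to dimension three and has recently been announced in all dimensions.
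\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

One measure of the flexibility of a complex manifold is the freedom with which parameterized holomorphic curves can be made to pass through it. This paper is concerned with the following property. A map is called holomorphic on a compact set if it is holomorphic on a neighbourhood of that set.

\begin{definition}\label{def:FIP}
A connected complex manifold $X$ has the {\em finite interpolation property} if for every compact bordered Riemann surface $M$, finite set $A\subset \mathring M$, holomorphic germs $\gamma_a:(M,a)\to X$ $(a\in A)$, and $k\in\N$ there is a holomorphic map $M\to X$ which agrees with $\gamma_a$ to order $k$ at each $a\in A$.
\end{definition}

This is the interpolation part of the Oka-1 property of Alarc\'on and Forstneri\v c \cite{AF}, restricted to compact sources. Since the points of $A$ are prescribed, it is a strong condition. Already for the unit disc $\D$ it gives maps with $f(0)=x$ and $f(\epsilon)=x'$ for all $x,x'\in X$ and $0<\epsilon<1$, and maps with arbitrary $f'(0)$. Hence, the Kobayashi pseudometric $d_X$ and its infinitesimal form both vanish identically.

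Campana \cite{Ca04} introduced the class of {\em special} manifolds, which admit no fibration onto an orbifold of general type (see Definition \ref{def:special}). It contains all rationally connected manifolds and all manifolds of Kodaira dimension zero, and it has members of every nonmaximal Kodaira dimension. He conjectured that a projective manifold $X$ is special if and only if $d_X\equiv0$ \cite[Sect.\ 9]{Ca04}. The expected link between special and Oka-1 manifolds is one of the motivations of \cite{AF}. We prove the forward implication of Campana's conjecture in a stronger form, using the following statement from birational geometry.

\smallskip
\noindent $(\mathrm M_n)$ {\em Every projective klt pair $(V,\Delta)$ of dimension at most $n$, with $\Delta$ a $\Q$-divisor and $K_V+\Delta$ pseudoeffective, has a good minimal model.}
\smallskip

This is classical for $n\le3$ (see \cite{KMM}), and it has been announced for all $n$ in the preprints \cite{OAImm,OAIab}. We use it only once and keep it as an explicit hypothesis.

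\begin{theorem}\label{th:special}
Assume $(\mathrm M_n)$. Then every special projective manifold of dimension $n$ has the finite interpolation property. In particular, its Kobayashi pseudometric vanishes identically.
\end{theorem}

Earlier results concern particular classes. Surfaces were studied by Buzzard and Lu \cite{BL}, and the vanishing of $d_X$ for K3 surfaces and many hyperk\"ahler manifolds is due to Kamenova, Lu, and Verbitsky \cite{KLV}. Kummer surfaces and elliptic K3 surfaces are Oka-1 by \cite{AF}, and all K3 surfaces are Oka according to \cite{OAIK3}. Rationally connected manifolds contain dense entire curves \cite{CW}, and they were recently shown to be Oka-1 \cite{DGX1} and Oka \cite{ADGWX}.

A special manifold is a tower of fibrations whose fibres are orbifolds of Calabi--Yau or Fano type \cite{Ca11}. Information about the individual fibres is not enough to climb this tower, because one must also lift large discs from the base. For rationally connected fibres, lifts are provided by the theorem of Graber, Harris, and Starr \cite{GHS}; see \cite{DGX1} for approximation of such lifts. A Calabi--Yau fibration need not have any rational section. Our main analytic result, Theorem \ref{th:CY}, shows that over a disc there are only local obstructions. It does not depend on $(\mathrm M_n)$.

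The lifting theorems are stated in Section \ref{sec:lifting}. After the preparatory Sections \ref{sec:cones}--\ref{sec:annulus}, they are proved in Section \ref{sec:proof}. We do not obtain Runge approximation or entire curves; see Problem \ref{prob:Oka1}.

We use the idea of summing second variations of a disc functional over a holomorphic frame which is unitary on the boundary. It is due to Du, Guo, and Xie \cite{DGX2} and to OpenAI \cite{OAIample}; see also Iwai's exposition \cite{Iwai}. Such frames go back to Wiener and Masani \cite{WM}. Those works, and subsequent ones such as \cite{QT}, produce rational curves or deduce positivity of the canonical bundle from hyperbolicity. What we add is a way to move the projection of a disc towards a prescribed map, together with a variational setting which allows singular orbifold fibres.

\section{Discs lift in fibrations with special fibres}\label{sec:lifting}

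A {\em fibration} is a surjective morphism $\pi:X\to Y$ of normal projective varieties with connected fibres. Suppose that $X$ and $Y$ are smooth. For a prime divisor $D\subset Y$, let $m(D)$ be the least multiplicity in $\pi^*D$ of a component mapped onto $D$, and set
\[
	\Delta_\pi=\sum_D\Big(1-\frac1{m(D)}\Big)D.
\]
The fibration is {\em neat} if some birational morphism from $X$ to a projective manifold contracts all divisors whose image in $Y$ has codimension at least two. The following is one of the equivalent definitions in \cite[Sects.\ 1--2]{Ca04}.

\begin{definition}\label{def:special}
A projective manifold is {\em special} if no smooth birational model of it admits a neat fibration $\pi$ onto a manifold $Y$ with $\dim Y>0$ and $K_Y+\Delta_\pi$ big.
\end{definition}

A {\em disc} in a projective variety is a holomorphic map from $\cD$. A disc, or a germ of a holomorphic curve, is {\em generic} if its image is Zariski dense. Generic discs and germs can be composed with dominant rational maps, so they do not depend on the birational model.

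\begin{theorem}\label{th:lifting}
Let $\pi:X\to Y$ be a fibration of projective manifolds whose very general fibre is special of dimension $n$, and assume $(\mathrm M_n)$. Let $g:\cD\to Y$ be a generic disc whose germ at every point of $\cD$ lifts to $X$. Given a finite set $A\subset\cD$, local lifts $\gamma_a$ of $g$ at the points $a\in A$, and $k\in\N$, there is a generic disc $f:\cD\to X$ with $\pi\circ f=g$ which agrees with $\gamma_a$ to order $k$ at each $a\in A$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:special}]
The case $M=\cD$ is Theorem \ref{th:lifting} with $Y$ a point. In general, compose with a holomorphic function $M\to\D$ which is injective on $A$ and has nonzero differential there.
\end{proof}

Theorem \ref{th:lifting} follows by repeated application of the next result. Let $X$ be a $\Q$-factorial projective variety, and let $\Delta=\sum_i(1-1/m_i)D_i$, where $D_i$ are distinct prime divisors and $m_i\in\N$. A fibration $\pi:X\to Y$ with $\dim Y<\dim X$ is {\em of Calabi--Yau type} for $\Delta$ if there is an effective $\Q$-divisor $B$ such that $(X,\Delta+B)$ is klt and $K_X+\Delta+B\sim_\Q0$ over a nonempty Zariski open subset of $Y$. Let $Z\subset X$ be a subvariety of codimension at least two containing the singular locus. A generic germ $\gamma:(\C,a)\to X$ is {\em $(\Delta,Z)$-regular} if $\gamma(a)\notin Z$ and its intersection multiplicity with each $D_i$ is divisible by $m_i$.

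\begin{theorem}\label{th:CY}
Let $\pi:X\to Y$ be of Calabi--Yau type for $\Delta$, let $Z$ be as above, and let $g:\cD\to Y$ be a generic disc. There is a finite set $A_0\subset\cD$ with the following property. Given a finite set $A$ with $A_0\subset A\subset\cD$, generic local lifts $\gamma_a$ of $g$ at the points $a\in A$, and $k\in\N$, there is a generic disc $f:\cD\to X$ such that
\begin{enumerate}[\rm (i)]
\item $\pi\circ f=g$,
\item $f$ agrees with $\gamma_a$ to order $k$ at each $a\in A$, and
\item $f$ is $(\Delta,Z)$-regular at every point of $\cD\setminus A$.
\end{enumerate}
\end{theorem}

Taking $\Delta=0$ and $Z=\varnothing$, and using Lemma \ref{lem:germs} (b), we obtain the following unconditional statement.

\begin{corollary}\label{cor:sections}
The conclusion of Theorem \ref{th:lifting} holds without $(\mathrm M_n)$ if the general fibre of $\pi$ has torsion canonical bundle. If in addition $Y$ is a curve, then $\pi$ has a holomorphic section over a holomorphically embedded closed disc in $Y$ if and only if every fibre over this disc has a component of multiplicity one.
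\end{corollary}

\begin{corollary}\label{cor:pullback}
If $\Delta_\pi=0$ in Theorem \ref{th:lifting}, then $d_X(x,x')=d_Y(\pi(x),\pi(x'))$ for all $x,x'\in X$.
\end{corollary}

\begin{proof}
The inequality $\ge$ always holds. By continuity we may assume that $\pi(x)$ and $\pi(x')$ are regular values. Outside a subvariety $Z\subset Y$ of codimension at least two, every fibre contains a point where $\pi$ is a submersion. A chain of discs from $\pi(x)$ to $\pi(x')$ can be perturbed so that its vertices are regular values and its discs are generic and avoid $Z$; use transversality and Lemma \ref{lem:germs} (a). By Theorem \ref{th:lifting} it then lifts to a chain from $x$ to $x'$.
\end{proof}

\begin{problem}\label{prob:Oka1}
Is every special projective manifold an Oka-1 manifold? Our proof gives no uniform bounds on a fixed compact set as the source is enlarged, so it does not yield maps from $\C$.
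\end{problem}

Here is an outline of the proof of Theorem \ref{th:CY}. Conditions (ii) and (iii) are built into a family of affine varieties over the disc, and we look for a section of this family. A section exists over a thin domain containing $A$. To enlarge the domain, we minimize a characteristic function of Nevanlinna type plus a large multiple of the distance from the projection of the curve to a given conformal map. Yau's theorem makes the second variation inequality almost sharp. This forces the extremal curve to have a variation which brings its projection closer to the conformal map, unless it is already very close.

\section{Germs of curves and families of cones}\label{sec:cones}

The first lemma is a form of N\'eron's smoothening; see \cite[Chapter 3]{BLR}.

\begin{lemma}\label{lem:dilatation}
Let $U\subset\C$ be a disc about $0$, let $V\subset U\times\C^N$ be an analytic set of pure dimension $d$, and let $t\mapsto(t,\gamma(t))$ be a germ of a section of $V$ at $0$. Assume that $V$ is smooth and submersive over $U$ at $(t,\gamma(t))$ for $t\ne0$. For large $k$, the closure of
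\[
	\{(t,y):t\ne0,\ (t,\gamma(t)+t^ky)\in V\}
\]
is smooth and submersive over $U$ along its fibre over $0$, and this fibre is connected.
\end{lemma}

\begin{proof}
We may assume that $\gamma=0$. Choose $N+1-d$ functions $P_i$ in the ideal of $V$ at the origin whose differentials in the variable $x\in\C^N$ are independent at $(t,0)$ for $t\ne0$. By the Smith normal form over $\C\{t\}$, linear changes of the $P_i$ and of $x$ give $P_i=t^{e_i}x_i+O(|x|^2)$. For $k>\max e_i$ we get $t^{-k-e_i}P_i(t,t^ky)=y_i+tR_i(t,y)$. Near $\{t=0\}$ these functions define a manifold of dimension $d$, submersive over $U$, whose central fibre is a linear space. The closure in question is an analytic subset of pure dimension $d$ of this manifold, so it is open and closed in it.
\end{proof}

\begin{lemma}\label{lem:germs}
Let $\pi:X\to Y$ be a fibration and $g$ a generic disc in $Y$.
\begin{enumerate}[\rm (a)]
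\item Let $M$ be a manifold with a holomorphic submersion onto a neighbourhood of $\cD$. Assume that, off finitely many fibres, a holomorphic map $M\to X$ is given which sends each fibre $M_\zeta$ openly into $\pi^{-1}(g(\zeta))$. Then every holomorphic section of $M$ over $\cD$ can be approximated, with jet interpolation on a finite set, by sections with Zariski dense image in $X$.
\item If $X$ and $Y$ are smooth, every local lift of $g$ agrees to any given order with a generic local lift.
\item If $X$ and $Y$ are smooth, $\gamma$ is a generic germ in $X$, and $k\in\N$, then every germ in $Y$ which agrees with $\pi\circ\gamma$ to sufficiently high order has a lift which agrees with $\gamma$ to order $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By a tubular neighbourhood of the graph \cite[Sect.\ 3.3]{F}, the nearby sections over a slightly larger disc with the given jets form an open set in a Banach space. Let $H$ be a very ample divisor on $X$. The sections whose image lies in a member of $|H|$ form a closed set. By Baire's theorem, it suffices to show that this set has empty interior.

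Given a section, choose finitely many points $\zeta_i$ such that every $\sigma\in H^0(X,H)$ which vanishes at their images vanishes on the whole image. If $\sigma\ne0$ is such, then it does not vanish identically on the irreducible fibre $\pi^{-1}(g(\zeta))$ for most $\zeta$, since $g$ is generic. A small perturbation fixing the values at the $\zeta_i$ makes $\sigma$ nonzero on the image. This lowers the dimension of the space of such $\sigma$, and we repeat.

(b) Apply Lemma \ref{lem:dilatation} to the pullback of $X$ by $g$, and then part (a) on a small disc.

(c) Work in local coordinates and put the Jacobian of $\pi$ along $\gamma$ in Smith normal form. For large $k$, the equation $\pi(\gamma+t^ky)=\pi(\gamma)+O(t^{2k})$ takes the form $y_i+tR_i(t,y)=0$ as above. The implicit function theorem solves it.
\end{proof}

From now until the end of Section \ref{sec:annulus} we are in the setting of Theorem \ref{th:CY}. Put $n=\dim X-\dim Y$ and $d=n+2$. Choose a log resolution $\wt X\to X$ of $(X,\Delta+B)$ which is the blowup of an ideal whose zero set has codimension at least two. Enlarge $Z$ so that it contains this zero set and the singular locus of $\supp(\Delta+B)$.

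\subsection{The cone}
Choose an ample $\Q$-divisor $L=H+\sum_iD_i/m_i$ with $H$ Cartier. Following Demazure \cite{De}, consider the normal affine cone
\[
	\wh X=\operatorname{Spec}\bigoplus_{j\ge0}H^0(X,\Ocal(\lfloor jL\rfloor))\subset\C^N,
\]
embedded by homogeneous generators $x_j$ of weights $d_j>0$. The complement of the vertex is the relative spectrum of $\bigoplus_{j\in\Z}\Ocal(\lfloor jL\rfloor)$ over $X$. It is a $\C^*$-bundle off $Z\cup\supp\Delta$. Near a point of $D_i\setminus Z$ at which $D_i=\{z_1=0\}$, it is the manifold
\begin{equation}\label{eq:root}
	\{(z,w,w'):w^{m_i}=z_1w',\ w'\ne0\},
\end{equation}
where $w$ has weight one. Thus, curves in $\wh X\setminus\{0\}$ lying over $X\setminus Z$ project to curves which meet $D_i$ with multiplicities divisible by $m_i$. Let $S\subset\wh X$ be the union of the vertex and the preimage of $Z\cup\supp(\Delta+B)$.

Fix a large and divisible integer $e$. Take general sections $F_1,\dots,F_{n+1}$ of $eL$, subject to the condition that $F_1$ and $F_2$ vanish on $Z$. They have no common zero on a general fibre of $\pi$. We regard them as weighted homogeneous polynomials on $\C^N$ and set
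\[
	\psi_0=\log\sum_{j=1}^{n+1}|F_j|^2,\qquad \rho=(|F_1|^2+|F_2|^2)\,\mathrm e^{-\psi_0}\le1 .
\]

Choose a smooth Zariski open set $Y_0\subset Y$ over which the following hold.
\begin{itemize}
\item The fibres of $\pi$ are irreducible, and the $F_j$ have no common zero.
\item The manifold $\wt X$, the strata of the normal crossing divisor of the resolution, and the part of $\wh X\setminus\{0\}$ over $X\setminus Z$ are submersive over $Y_0$.
\item For some $m\in\N$ there is a relative $m$-canonical form $\Omega$ on $X$ with divisor $-m(\Delta+B)$.
\end{itemize}
The relative pluriform $\wh\Omega=(dw/w)^{m}\wedge\Omega$ on the cone is $\C^*$-invariant. By \eqref{eq:root} it has no zeros over $\pi^{-1}(Y_0)\setminus Z$.

Set $A_0=\cD\cap g^{-1}(Y\setminus Y_0)$, and choose an open disc $U\supset\cD$ with $g(U\setminus A_0)\subset Y_0$. We denote its coordinate by $\zeta$. Add to $A$ one more point $a_0\in\D$, together with a local lift $\gamma_{a_0}$ whose value at $a_0$ lies outside $\{F_1=0\}\cup\supp(\Delta+B)$.

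\subsection{Building in the jets}
Each $\gamma_a$ lifts to a meromorphic germ in $\wh X$ which is not identically zero. Acting by a high power of $\zeta-a$, we obtain a holomorphic germ $\wh\gamma_a$, possibly passing through the vertex. At $a_0$ we take a lift with $\wh\gamma_{a_0}(a_0)\notin S$. Let $q(\zeta)=\prod_{a\in A}(\zeta-a)$, let $k'$ be large, and let $x^0:\C\to\C^N$ be a polynomial map with the same $k'$-jets as the $\wh\gamma_a$. Substitute
\[
	x=x^0(\zeta)+q(\zeta)^{k'}y .
\]
Let $W\subset U\times\C^N$ be the closure of the set of $(\zeta,y)$ such that $\zeta\notin A$ and $x$ is a point of $\wh X\setminus\{0\}$ lying over $g(\zeta)$. This is an analytic set of pure dimension $d$. Over $U\setminus A$ we also use $(\zeta,x)$ as coordinates.

Let $q_1$ be a polynomial with zeros only in $A$, vanishing at each $a$ to the same order as $(F_1,F_2)\circ\wh\gamma_a$. For large $k'$, the map
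\[
	\delta=(\delta_1,\delta_2)=(F_1(x),F_2(x))/q_1(\zeta)
\]
is holomorphic on $U\times\C^N$, and it is a nonzero constant on each fibre over $A$. By Lemma \ref{lem:dilatation},
\[
	W^\circ=W\setminus\{\delta=0\}
\]
is a manifold, and $W^\circ\to U$ is a surjective submersion with connected fibres. If $k'$ is large enough, every holomorphic section of $W^\circ$ over $\cD$ with generic projection to $X$ gives a disc satisfying (i)--(iii). By Lemma \ref{lem:germs} (a), {\em it therefore suffices to find one holomorphic section of $W^\circ$ over $\cD$.}

Multiplying the inverse of $d\zeta^m\wedge\wh\Omega$ by a power of $q$ gives a holomorphic section $\chi$ of $(\Lambda^dTW^\circ)^{\otimes m}$, which is meromorphic on $W$. For a Hermitian form $Q$ on a tangent space of $W^\circ$ with basis $v_1,\dots,v_d$, set
\[
	\Det Q=\det\big(Q(v_i,v_j)\big)\,\Big|\frac{\chi}{(v_1\wedge\dots\wedge v_d)^m}\Big|^{2/m}.
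\]
This does not depend on the basis. We define $\Det^{\rm v}Q$ by the same formula, taking $v_1,\dots,v_{d-1}$ tangent to the fibre, $d\zeta(v_d)=1$, and only the minor with $i,j<d$.

\begin{lemma}\label{lem:fields}
For every compact convex set $L'\subset U\times\C^N$ there are $l\in\N$ and finitely many holomorphic vector fields $\xi_j$ on $U\times\C^N$, tangent to $W$ and with coefficients in the ideal $(\delta_1,\delta_2)$, such that near $L'$ the following hold. The $\xi_j$ span $TW^\circ$, and $\delta_1^l\chi$ and $\delta_2^l\chi$ are linear combinations, with holomorphic coefficients, of $m$-fold products of the sections $\xi_{j_1}\wedge\dots\wedge\xi_{j_d}$.
\end{lemma}

\begin{proof}
The sheaf of vector fields preserving the ideal of $W$ is coherent. Take global sections which generate it near $L'$, and multiply them by $\delta_1$ and $\delta_2$. The functions $\varphi$ for which $\varphi\chi$ lies in the sheaf generated by the indicated products form a coherent ideal. Its zero set lies in $\{\delta=0\}$. Apply the Nullstellensatz and Cartan's Theorem B.
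\end{proof}

Over $U\setminus A$ we use the $\C^*$-invariant Hermitian metric
\[
	H_0=|d\zeta|^2+\sum_j\exp(-d_j\psi_0/e)\,|dx_j|^2 .
\]
Over a compact set $\Sigma\subset U\setminus A$, the set $W\cap\{\psi_0=0\}$ is compact. Lemma \ref{lem:fields} and invariance therefore give
\begin{equation}\label{eq:DetH0}
	\Det H_0\le C\rho^{-l}\quad\text{over }\Sigma
\end{equation}
for some $C$ and $l$.

\section{Two potentials with almost the same volume form}\label{sec:potentials}

We write $\Lcal$ for the Levi form. For $0<\alpha<1$ put $E_\alpha(t)=(\mathrm e^{\alpha t}-1)/\alpha$. This function is convex and increasing in $t$, and it decreases to $t$ as $\alpha\to0$.

\begin{lemma}\label{lem:potentials}
There is a smooth function $\beta$ on $U\setminus A$ with the following property. Given a compact set $\Sigma\subset U\setminus A$ and $\epsilon>0$, there are a plurisubharmonic function $\psi^-$ on $W^\circ$, a continuous function $\psi^+$ on the part of $W^\circ$ over $\Sigma$, and constants $C,l$ such that $\psi^-$ is smooth where $x\notin S$ and constant on the fibre over $a_0$, and the following hold over $\Sigma$ for all $\alpha$.
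\begin{enumerate}[\rm (a)]
\item $\psi^-$ is continuous, and $\psi^-\le\psi_0+(C\rho)^{-1}\le\psi^+\le\psi_0+C\rho^{-1}$.
\item $\Det^{\rm v}\Lcal E_\alpha(\psi^-)\ge\alpha\exp\big(\beta-\epsilon+(n+1)\alpha\psi^-\big)$ where $x\notin S$.
\item At each point, $\psi^+$ equals one of two smooth functions $\psi_1,\psi_2$, called the active branch, which majorizes $\psi^+$ wherever $\rho$ is at least half of its value at that point. Both branches are restrictions of functions of $(\zeta,x)$ whose first and second derivatives, measured in $H_0$, are at most $C\rho^{-l}$ on $W^\circ$.
\item Let $\Lcal E_\alpha(\psi^+)$ be computed with the active branch. If it is positive definite on the tangent space to the fibre, then
\[
	\Det^{\rm v}\Lcal E_\alpha(\psi^+)\le\alpha\exp\big(\beta+\epsilon+(n+1)\alpha\psi^+\big),
\]
and $\Lcal E_\alpha(\psi^+)(v)\le C\mathrm e^{\alpha\psi^+}$ for some tangent vector $v$ with $d\zeta(v)=1$.
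\end{enumerate}
\end{lemma}

\begin{proof}
Let $\wt X_\zeta$ be the fibre of $\wt X$ over $g(\zeta)$ for $\zeta\notin A$. The form $\omega=\ddb\psi_0$ is smooth and semipositive on it, and $\int\omega^n>0$. Let $\nu$ be the multiple of $|\Omega|^{2/m}$ with this total mass. In local coordinates, $\nu$ is a smooth positive form times $\prod_i|z_i|^{-2a_i}$, where $a_i<1$ by the klt condition. The normalizing factor is smooth in $\zeta$ since the family is log smooth.

Suppose that $\psi-\psi_0$ is $\C^*$-invariant. We have $\Lcal E_\alpha(\psi)=\mathrm e^{\alpha\psi}(\Lcal\psi+\alpha|\partial\psi|^2)$. The generator of the action lies in the kernel of $\Lcal\psi$, and $\partial\psi$ takes the value $e$ on it. Hence, where $x\notin S$, the form $\Lcal E_\alpha(\psi)$ is positive on the fibre if and only if $\ddb\psi>0$ on $\wt X_\zeta$, and
\begin{equation}\label{eq:MA}
	\Det^{\rm v}\Lcal E_\alpha(\psi)=\alpha\,\mathrm e^{\beta(\zeta)+(n+1)\alpha\psi}\,\frac{(\ddb\psi)^n}{\nu}
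\end{equation}
for a smooth function $\beta$ independent of $\psi$ and $\alpha$.

We shall use Yau's theorem \cite{Yau}: a K\"ahler class contains a unique K\"ahler form with any given smooth positive volume form of the right mass. By the implicit function theorem, its normalized potential depends smoothly on parameters.

\smallskip
\noindent{\em The function $\psi^-$.} Fix $\epsilon_1>0$ with $(1-\epsilon_1)^{n+1}\ge\mathrm e^{-\epsilon}$. Let $\psi_X$ be the homogeneous potential on $\wh X$ of a Fubini--Study form of $|eL|$. Let $\sigma_0$ be the section defining the exceptional divisor of the blowup $\wt X\to X$. For a suitable metric and all small $t>0$, the function $\psi_t=\psi_X+t\log|\sigma_0|^2$ is, off this divisor, a potential of a K\"ahler form $\omega_t$ on $\wt X$. Fix $t$ such that the $\omega_t$-volume of the fibres exceeds $(1-\epsilon_1)\int\omega^n$.

Let $\sigma_i$ define the components with $a_i>0$, and choose $b>0$ with $b<1-a_i$ for all of them. For small $t'>0$, the function $\psi_c=\psi_t+t'\sum_i|\sigma_i|^{2b}$ is a potential of a conical K\"ahler metric. Its volume form on the fibres dominates a constant times $\prod_i|z_i|^{2b-2}$. Hence, over $\Sigma$ we have $\epsilon_1^n(\ddb\psi_c)^n\ge\nu$ in a neighbourhood $O$ of these components.

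Choose smooth positive volume forms on the fibres with mass $\int\omega_t^n$ which, over $\Sigma$, are at least $(1-\epsilon_1)\nu$ outside $O$. Write them as $(\omega_t+\ddb\varphi)^n$. Let $0\le\theta\le1$ be a smooth function with compact support in $U\setminus A$ which equals one near $\Sigma$. The form $\omega_t+\ddb(\theta\varphi)$ is positive on the fibres. Therefore, for large $C'$,
\[
	\psi^-=(1-\epsilon_1)(\psi_t+\theta\varphi+C'|\zeta|^2)+\epsilon_1\psi_c
\]
is plurisubharmonic on $W^\circ$. Here we use that $\psi_t$ and $\psi_c$ extend to plurisubharmonic functions on the normal variety $\wh X$. Over $\Sigma$ we have $(\ddb\psi^-)^n\ge\mathrm e^{-\epsilon}\nu$, which gives (b), and $\psi^--\psi_0$ is bounded above.

\smallskip
\noindent{\em The branch $\psi_1$.} Fix a K\"ahler form $\wt\omega$ on $\wt X$. Over a neighbourhood of $\Sigma$, multiply $\nu$ by a cutoff function vanishing near $\{\rho=0\}$ and near the normal crossing divisor, and rescale. For small $t\in(0,1)$ this gives smooth forms $\nu'$ with
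\[
	0\le\nu'\le\mathrm e^\epsilon\nu,\qquad
	\int(\nu'+t^n\wt\omega^n)=\int\big((1+2t)\omega+t\wt\omega\big)^n .
\]
Solve $\big((1+2t)\omega+t\wt\omega+\ddb\varphi'\big)^n=\nu'+t^n\wt\omega^n$ on the fibres, and set
\[
	\psi_1=\psi_0+\varphi'+2t\log(1/\rho).
\]
Then $\ddb\psi_1\le(1+2t)\omega+\ddb\varphi'$. Where $\ddb\psi_1$ is positive on the fibre, we get
\[
	(\ddb\psi_1)^n+t^n\wt\omega^n\le(\ddb\psi_1+t\wt\omega)^n\le\nu'+t^n\wt\omega^n .
\]
This gives the first inequality in (d). It also shows that the point lies over $\supp\nu'$. This is a compact set near which $\psi_1-\psi_0$ is smooth, so the second inequality holds for a suitable $v$ with $\partial\psi_1(v)=0$.

\smallskip
\noindent{\em The branch $\psi_2$.} Set
\[
	\psi_2=\psi_0+C_1+t\log(1/\rho)+\rho_1/\rho .
\]
Choose $C_1$ so large that $\psi_2>\psi_1$ where $\rho\ge t/2$. Then choose $\rho_1>0$ so small that $\psi_2<\psi_1$ where $\rho_1\le\rho\le2\rho_1$. Define $\psi^+=\min(\psi_1,\psi_2)$ where $\rho\ge\rho_1$, and $\psi^+=\psi_2$ where $\rho\le2\rho_1$. Adding the same constant to both branches gives (a).

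The function $\psi_2$ is the pullback of a function on $\C^{n+1}$ by $F=(F_1,\dots,F_{n+1})$. On the line $s\mapsto F+s(-\overline F_2,\overline F_1,0,\dots,0)$ this function depends only on $|s|^2$, and the coefficient of $|s|^2$ is at most $\rho-t(1-\rho)$. This is negative where $\psi_2$ is active. Either this direction lifts to the fibre of $W^\circ$, or $dF$ has a kernel on that fibre. In both cases $\Lcal E_\alpha(\psi_2)$ is not positive definite on the fibre, so (d) is vacuous.

It remains to check the bounds in (c), which are obvious except for $\varphi'$. This is a smooth function of $\zeta$ and of a point of $\wt X$. The rational map $\wh X\dashrightarrow\wt X$ is given by homogeneous polynomials whose common zeros on $\wh X$ lie in $\{F_1=F_2=0\}$. The bounds follow from the Nullstellensatz and homogeneity.
\end{proof}

\section{A variational principle for discs}\label{sec:variational}

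Integrals over $\T=b\D$ are taken with respect to the normalized arc length, and $\|\cdot\|_2$ is the norm of the Hardy space $H^2$. We refer to \cite{Ga} for inner and outer functions and for the Smirnov class $N^+$.

Fix a family $\Fcal$ of injective holomorphic maps $h_*:r_1\D\to U$, $r_1>1$, which is compact in the compact-open topology and satisfies $h_*(0)=a_0$ and $A\subset h_*(\D)$. There are $r_0,\lambda_0\in(0,1)$ and a compact set $\Sigma\subset U\setminus A$ such that for every $h_*\in\Fcal$,
\begin{itemize}
\item $\Sigma$ contains the closed disc of radius $\lambda_0$ about $h_*(z)$ for $r_0\le|z|\le1$, and
\item $(h_*+u)'$ has no zeros on $r_0\cD$ if $u\in H^\infty$ and $\|u\|_\infty\le\lambda_0$.
\end{itemize}

\begin{definition}\label{def:admissible}
Given $h_*\in\Fcal$, let $\Scal$ be the set of bounded holomorphic maps $f:\D\to W^\circ$ with the following properties. Here and below, $h=\zeta\circ f$ and $u=h-h_*$.
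\begin{enumerate}[\rm (S1)]
\item $u(0)=0$ and $\|u\|_\infty\le\lambda_0$.
\item $\delta_1\circ f$ and $\delta_2\circ f$ have no common inner factor.
\item On $\T$, the function $\psi_0\circ f$ is bounded and $\exp(\alpha/\rho\circ f)$ is integrable for some $\alpha>0$.
\end{enumerate}
\end{definition}

Conditions (S2) and (S3) hold for holomorphic maps $\cD\to W^\circ$ satisfying (S1). Note that $x(f(0))=\wh\gamma_{a_0}(a_0)$ does not depend on $f\in\Scal$. In particular, $\delta_1(f(0))$ is a fixed nonzero number, and $x(f(z))\in S$ only for a discrete set of $z\in\D$.

The functional that we shall minimize is not lower semicontinuous under weak convergence, and condition (S2) is not closed even in $H^2$. We handle both difficulties by a variant of the Borwein--Preiss principle \cite{BP}.

\begin{lemma}\label{lem:variational}
Let $\Phi:\Scal\to\R\cup\{+\infty\}$ be bounded below and somewhere finite. Assume the following.
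\begin{enumerate}[\rm (a)]
\item The set $\Scal'=\{\Phi<\infty\}$ is bounded in $H^\infty$.
\item For $f$ in any sublevel set of $\Phi$, the functions $\log|\delta\circ f|$ are uniformly integrable on $\T$.
\item If $f_j\to f$ in $H^2$, the $\Phi(f_j)$ are bounded, and $f$ satisfies {\rm (S2)}, then $f\in\Scal$ and $\Phi(f)\le\liminf\Phi(f_j)$.
\end{enumerate}
Then there are arbitrarily small $\epsilon'>0$ and maps $f\in\Scal$ with $\Phi(f)\le\inf\Phi+1$ such that the functional
\[
	\Phi^\sharp(f)=\Phi(f)+\epsilon'\int_\T\big(|f|^2+\log|\delta\circ f|\big)
\]
has the following property. For every holomorphic family $f_t\in\Scal'$ with $f_0=f$, the mean of $\Phi^\sharp(f_t)$ over a small circle about $t=0$ is at least $\Phi^\sharp(f)$.
\end{lemma}

\begin{proof}
Set
\[
	T_r(f)=\int_\T\log|\delta\circ f(z)|-\int_\T\log|\delta\circ f(rz)| .
\]
This is nonnegative, decreasing in $r$, and uniformly bounded on $\Scal'$. If $\delta\circ f$ has no zeros, then $\lim_{r\to1}T_r(f)$ is the mass of its common singular inner factor. Thus, (S2) is then equivalent to $T_r(f)\to0$.

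Fix $j\ge2$. By Montel's theorem and the fixed value $\delta_1(f(0))\ne0$, there is $c_j\in(0,1/j)$ with the following property. For each $f_j\in\Scal'$ there is a radius $r\in(1-1/j,1)$ such that $\delta_1\circ f$ has no zeros on $r\T$ whenever $f\in\overline{\Scal'}$ and $\|f-f_j\|_2^2\le2c_j$. On this ball let $R_j(f)$ be the product of the values of $\delta_2\circ f$ at the zeros of $\delta_1\circ f$ in $r\D$, scaled so that $|R_j|\le1$. This resultant is continuous, it is holomorphic in holomorphic families, and it vanishes exactly when $\delta\circ f$ has a zero in $r\D$. Put
\[
	P_j(f)=\min\big\{c_j,\ \|f-f_j\|_2^2-t_j\log|R_j(f)|\big\}+T_{r_j}(f),
\]
where the minimum is $c_j$ outside the ball. Given $f_j$, we choose $t_j>0$ and $r_j<1$ such that $P_j(f_j)<c_j/4$. We have $0\le P_j\le C$ on $\Scal'$ with $C$ independent of all choices.

Choose $\epsilon_j>0$ with a small sum $\epsilon'$ such that $C\sum_{i>j}\epsilon_i<\epsilon_jc_j/8$. Starting from $\Phi_1=\Phi$, pick $f_j$ with $\Phi_{j-1}(f_j)<\inf\Phi_{j-1}+\epsilon_jc_j/4$ and set $\Phi_j=\Phi_{j-1}+\epsilon_jP_j$. The limit functional satisfies
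\[
	\inf\Phi_\infty\le\Phi_\infty(f_j)<\inf\Phi_{j-1}+\tfrac58\epsilon_jc_j,
	\qquad \Phi_\infty\ge\inf\Phi_{j-1}+\epsilon_jP_j .
\]
Hence, for each $j$, a minimizing sequence of $\Phi_\infty$ eventually satisfies $P_j<3c_j/4$. It is therefore a Cauchy sequence in $H^2$, and its limit $f$ has $R_j(f)\ne0$ for all $j$. So $\delta\circ f$ has no zeros. By (b), each $T_{r_j}$ is continuous along the sequence, whence $T_{r_j}(f)\le c_j$ and $f$ satisfies (S2). By (c), $f$ minimizes $\Phi_\infty$.

Finally, $P_j(f_t)-\int_\T(|f_t|^2+\log|\delta\circ f_t|)$ is superharmonic in $t$. Hence, so is $(\Phi_\infty-\Phi^\sharp)(f_t)$, and the assertion follows.
\end{proof}

\section{Extending a holomorphic section across an annulus}\label{sec:annulus}

The following lemma is the main step in the proof of Theorem \ref{th:CY}. What matters is that the exponent $8/5$ exceeds $3/2$.

\begin{lemma}\label{lem:main}
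There are $C,\eta_0>0$ such that the following holds for all $h_*\in\Fcal$ and $0<\eta\le\eta_0$. If $\Scal$ contains a map with $\|u\|_\infty\le\eta$, then it contains a map with $\|u\|_2\le C\eta^{8/5}$.
\end{lemma}

\begin{proof}
We may assume that $\|u\|_2\ge\eta^{8/5}$ for all $f\in\Scal$. Set $\epsilon=\eta^4$ and take $\psi^\pm$ from Lemma \ref{lem:potentials}. Functions on $W^\circ$ which appear in integrals are understood to be composed with $f$.

\smallskip
\noindent{\em Step 1: The distance to $h_*$.}
Let $p(v)=|v|^2/(1-|v|^2)$ for $|v|<1$, and $p(v)=+\infty$ otherwise. Set
\[
	J(u)=\min_{\lambda>0}\ \lambda^8\int_\T p(u/\lambda),\qquad J_0=\inf_{f\in\Scal}J(u).
\]
A minimizing $\lambda$ satisfies $\lambda\ge\|u\|_\infty$ and $\lambda^6\|u\|_2^2\le J(u)$. Hence $0<J_0<(2\eta)^8$. If $J(u)\le(2\eta)^8$ and $\eta_0$ is small, then
\begin{equation}\label{eq:lambda}
	\eta^{8/5}\le\lambda\le3\eta^{4/5}<\lambda_0,\qquad \int_\T p(u/\lambda)\le\eta^{-5}.
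\end{equation}
Choose $M\ge1$ so large that the last bound implies
\begin{equation}\label{eq:M}
	\int_\T\log\Big(1+\frac{3(1+p(u/\lambda))^3}{M}\Big)\le\epsilon .
\end{equation}
Then choose $\kappa$ with $(M/\kappa)^{1/2}<J_0/8$, and put $\Gamma(t)=(1-\mathrm e^{-\kappa(t-J_0)})/\kappa$.

Let $u_\infty$ be a locally uniform limit of a minimizing sequence for $J$, and let $h_\infty=h_*+u_\infty$. The functional
\[
	\wt J(u)=J(u)+\int_\T|(u-u_\infty)(z/2)|^2
\]
has the same infimum $J_0$, and each of its minimizing sequences converges locally uniformly to $u_\infty$.

\smallskip
\noindent{\em Step 2: Extremal discs.}
Let $\mu_0$ be the normalized area measure on a closed annulus $\{r'\le|z|\le r''\}$ which contains no critical point of $h_\infty$, where $r_0<1-\epsilon<r'<r''<1$. The finitely many critical points $z_0$ of $h_\infty$ in $r'\D$ satisfy $|z_0|>r_0$. Let $\mu_{z_0,j}$ be the normalized area measure on $\{2^{-j-1}<|z-z_0|<2^{-j}\}$, and set
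\[
	\mu=\mu_0+c_0\sum_{z_0}\sum_{j\ge j_0}j^{-2}\mu_{z_0,j}.
\]
We take $j_0$ so large that the small annuli lie in $\{r_0<|z|<r'\}$. Let $\Pcal$ denote the Poisson integral, and define $\varrho$ on $\T$ by
\[
	\int_\T\varphi\varrho=\epsilon\int_\T\varphi+\int\Pcal[\varphi]\,d\mu .
\]
We take $c_0>0$ so small that $1\le\varrho\le1+2\epsilon$.

For $\Lambda$ large and $\alpha,\tau>0$ small, define
\[
	\Phi(f)=\int_\T E_\alpha(\psi^+)\varrho-\int E_\alpha(\psi^-)\,d\mu+\int_\T p(\tau\psi_0)+\Lambda\,\Gamma(\wt J(u)).
\]
The functions $E_\alpha(\psi^-)\circ f$ and $\psi_0\circ f$ are subharmonic and bounded above. By Lemma \ref{lem:potentials} (a), the sum of the first two terms is at least
\begin{equation}\label{eq:coercive}
	\epsilon\int_\T E_\alpha(\psi^+)\ge\epsilon\int_\T\psi^+\ge\epsilon\,\psi_0(f(0))+\frac\epsilon C\int_\T\frac1\rho .
\end{equation}
If $\Phi(f)<\infty$, then $|\psi_0\circ f|<1/\tau$ on $\T$. Together with \eqref{eq:coercive}, this gives conditions (a) and (b) of Lemma \ref{lem:variational}. Condition (c) follows from Fatou's lemma, since the integral with respect to $\mu$ is continuous.

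For a fixed $f\in\Scal$, the first three terms of $\Phi$ stay bounded as $\alpha,\tau\to0$. Testing with a minimizing sequence for $\wt J$, we find $\Lambda_k\to\infty$ such that $\inf\Phi=o(\Lambda_k)$ for all sufficiently small $\alpha_k$ and $\tau_k$. We choose $\alpha_k$ with $\alpha_k\Lambda_k\to0$. The number $\tau_k$, and after it $\epsilon'_k$, will be subject to further smallness conditions. Lemma \ref{lem:variational} gives maps $f_k\in\Scal$. {\em From now on we drop the index $k$, and limits refer to $k\to\infty$.}

By \eqref{eq:coercive},
\begin{equation}\label{eq:limits1}
	\int_\T E_\alpha(\psi^+)=o(\Lambda),\qquad \wt J(u)\to J_0,\qquad h\to h_\infty\ \text{locally uniformly}.
\end{equation}
In particular \eqref{eq:lambda} holds. We fix a minimizing $\lambda$ and write $p$ for $p(u/\lambda)$. By \eqref{eq:coercive} and \eqref{eq:limits1}, $\int_\T(\mathrm e^{\alpha\psi^+}-1-\alpha\psi^+)\to0$, so $\int_\T|\alpha\psi^+|\to0$. Since $\psi^-(f(0))$ is a fixed finite number, subharmonicity and Jensen's formula give
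\begin{equation}\label{eq:limits2}
	\alpha\psi^-\circ f\to0,\qquad \Lambda^{-1}\Lcal E_\alpha(\psi^-)(f')\to0\qquad\text{in }L^1_{\rm loc}(\D).
\end{equation}
On $\T$ define
\[
	\Theta=\rho^{-1}+p+p(\tau\psi_0)+\mathrm e^{\alpha\psi^+}\ge1+p.
\]
Then $\int_\T\Theta\le C\Lambda$ with $C$ independent of $\tau$.

\smallskip
\noindent{\em Step 3: The second variation.}
Take vector fields $\xi_j$ from Lemma \ref{lem:fields} for a set $L'\supset f(\D)$. Let $O$ be the outer function with $|O|=\Theta^{-l}$ on $\T$, where $l$ is large. Consider sections of $f^*TW^\circ$ of the form
\begin{equation}\label{eq:variations}
	s=zO\sum_jv_j\,\xi_j\circ f,\qquad v_j\in H^\infty .
\end{equation}
Let $f_t(z)$ be obtained from $f(z)$ by successively following the flows of the $\xi_j$ for the times $tzO(z)v_j(z)$. This is a holomorphic family with initial velocity $s$.

The coefficients of the $\xi_j$ lie in $(\delta_1,\delta_2)$, so $|\delta\circ f_t|$ and $|\delta\circ f|$ are uniformly comparable on $\D$. Hence $f_t$ satisfies (S2). On $\T$, the derivatives of $f_t$ in $t$ are $O(\Theta^{-l})$. For small $t$, the quantities $\rho$, $1-|u/\lambda|^2$, and $1-(\tau\psi_0)^2$ therefore change by a factor of at most two, and the active branch changes by at most one. Thus $f_t\in\Scal$ and $\Phi(f_t)<\infty$.

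We bound $\Phi^\sharp(f_t)$ from above, with equality at $t=0$, by freezing $\lambda$ and the active branch at each point of $\T$. By Lemma \ref{lem:potentials} (c) and the choice of $O$, the resulting integrands on $\T$ have uniformly bounded first and second derivatives in $t$. So we can differentiate under the integral. For the integral with respect to $\mu$ we use plurisubharmonicity and Fatou's lemma.

The Levi form of $\wt J$ with $\lambda$ frozen is at most $3\int_\T(1+p)^3|d\zeta(s)|^2$, and its complex derivative is
\[
	\ell(s)=\lambda^6\int_\T(1+p)^2\,\bar u\,d\zeta(s)+\int_\T\big(\overline{(u-u_\infty)}\,d\zeta(s)\big)(z/2).
\]
The Levi form of $p(\tau\psi_0)$ is at most $C\tau\Theta^3H_0$. The same holds for the integrand added in $\Phi^\sharp$ if $\epsilon'$ is small enough. Put $\Lambda'=M\Lambda$, and define on $\T$
\[
	Q=\varrho\,\Lcal E_\alpha(\psi^+)+\big(\varrho\Lambda'+3\Lambda(1+p)^3\big)|d\zeta|^2,
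	\qquad G=Q_++C_0\tau\Theta^4H_0 .
\]
Here $Q_+$ is the positive part of $Q$ with respect to $H_0$, and $C_0$ is a large constant independent of $\tau$. We have $\Gamma''=-\kappa\Gamma'$. Adding the term with $\Lambda'$ to both sides of the inequality given by Lemma \ref{lem:variational}, we obtain
\begin{equation}\label{eq:stability}
	\Lambda'\int_\T|d\zeta(s)|^2\varrho+\int\Lcal E_\alpha(\psi^-)(s)\,d\mu
	+\Lambda\kappa\,\Gamma'(\wt J(u))\,|\ell(s)|^2\le\int_\T G(s).
\end{equation}

\smallskip
\noindent{\em Step 4: A frame which is unitary on the boundary.}
The sections \eqref{eq:variations} have finite norm $\|s\|^2=\int_\T G(s)$. Let $\Hcal$ be their completion. Since $G$ dominates a multiple of the Euclidean metric, the elements of $\Hcal$ are sections of $f^*TW^\circ$ of class $H^2$. The functional $\ell$ is continuous on $\Hcal$, and \eqref{eq:stability} extends to $\Hcal$ by Fatou's lemma.

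Multiplication by $z$ is an isometry of $\Hcal$, and $\bigcap_jz^j\Hcal=0$. Let $(s_i)$ be an orthonormal basis of $\Hcal\ominus z\Hcal$. Then $(z^js_i)_{i,j}$ is an orthonormal basis of $\Hcal$. Comparing Fourier coefficients shows that the $s_i$ are $G$-orthonormal almost everywhere on $\T$, so there are at most $d$ of them. Every $zO\,\xi_j\circ f$ is a combination of the $s_i$ with coefficients in $H^2$. Hence there are exactly $d$, and $s_1/z,\dots,s_d/z$ is a holomorphic frame of $f^*TW^\circ$ on $\D$.

Consider the holomorphic function
\[
	\Psi=z^{md}\,(\chi\circ f)/(s_1\wedge\dots\wedge s_d)^m .
\]
Since $O$ is outer, Lemma \ref{lem:fields} shows that $(\delta_i\circ f)^{l'}\Psi\in N^+$ for $i=1,2$ and some $l'$. By (S2) it follows that $\Psi\in N^+$. On $\T$ we have $|\Psi|^{2/m}=\Det G$. Therefore
\begin{equation}\label{eq:Psi}
	\tfrac2m\log|\Psi|\le\Pcal[\log\Det G]\quad\text{on }\D .
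\end{equation}

Let us estimate $\Det G$. If $Q$ is not positive definite, then $\Det Q_+=0$. Otherwise $\Det Q\le Q(v)\Det^{\rm v}Q$ for every $v$ with $d\zeta(v)=1$. In both cases Lemma \ref{lem:potentials} (d) gives
\[
	\Det Q_+\le\alpha\Lambda'\,\mathrm e^{\beta(h)+\epsilon+(n+1)\alpha\psi^+}\varrho^d
	\Big(1+\frac{3(1+p)^3}{M}+\frac{C\mathrm e^{\alpha\psi^+}}{\Lambda'}\Big).
\]
By \eqref{eq:DetH0} and Lemma \ref{lem:potentials} (c), $\Det G\le\Det Q_++C\tau\Theta^{l''}$ with $C$ and $l''$ independent of $\tau$. Since $\int_\T\Theta$ is bounded independently of $\tau$, we can choose $\tau$ so small that $\int_\T\log(1+C\tau\Theta^{l''}/\alpha)\to0$.

{\em In the rest of the proof, the constants $C$ are independent of $\eta$ and $h_*$.} Using \eqref{eq:M} we get
\begin{equation}\label{eq:DetG}
	\log\Det G\le\log(\alpha\Lambda')+\beta(h)+R,\qquad R\ge0,\quad\limsup\int_\T R\le C\epsilon .
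\end{equation}

\smallskip
\noindent{\em Step 5: The frame is almost unitary on the support of $\mu_0$.}
Let $K(z)$ be the Gram matrix of $s_1(z),\dots,s_d(z)$ for the form $H=\Lcal E_\alpha(\psi^-)+\Lambda'|d\zeta|^2$. The function $|d\zeta(s_i)|^2$ is subharmonic, so summing \eqref{eq:stability} over the frame gives
\begin{equation}\label{eq:trace}
	\int\tr K\,d\mu\le d .
\end{equation}
Since $\Lcal E_\alpha(\psi^-)\ge0$, we have $\Det H\ge\Lambda'\Det^{\rm v}\Lcal E_\alpha(\psi^-)$. Also $\Det H=|z|^{-2d}|\Psi|^{2/m}\det K$. By Lemma \ref{lem:potentials} (b), \eqref{eq:Psi}, and \eqref{eq:DetG}, for almost every $z$ with $|z|>r_0$,
\begin{equation}\label{eq:detK}
	\log\det K\ge\beta(h)-\Pcal[\beta(h)]-\Pcal[R]-\epsilon+(n+1)\alpha\psi^-+2d\log|z| .
\end{equation}

Pass to a subsequence with $\|u\|_2\to\sigma$. Then $\sigma\ge\eta^{8/5}$, so $\epsilon\le\sigma^2\le1$. For $|z|\ge r_0$ we have
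\[
	\beta(h)=\beta(h_*)+2\operatorname{Re}\big(\beta_\zeta(h_*)u\big)+O(|u|^2).
\]
The functions $\beta(h_*)$ and $\beta_\zeta(h_*)$ are uniformly smooth. By expansion in Fourier series, the means of the first two terms over $r\T$ and over $\T$ differ by $O(1-r)$. Integrating \eqref{eq:detK} and using \eqref{eq:limits2}, we get
\[
	\liminf\int\log\det K\,d\mu_0\ge-C\sigma^2 .
\]
With \eqref{eq:trace}, the nonnegative function $N=\tr K-d-\log\det K$ satisfies $\limsup\int N\,d\mu_0\le C\sigma^2$. Applying $\mathrm e^{-t}-1+t\ge t^2/(2+t)$ $(t\ge0)$ to the least eigenvalue gives $\log^+\|K^{-1}\|\le N+\sqrt{2N}$. Hence
\begin{equation}\label{eq:Kinv0}
	\limsup\int\log^+\|K^{-1}\|\,d\mu_0\le C\sigma .
\end{equation}
On the small annuli we use $\|K^{-1}\|\le(\tr K)^{d-1}/\det K$. By \eqref{eq:trace} and \eqref{eq:detK},
\begin{equation}\label{eq:Kinvj}
	\limsup\int\log^+\|K^{-1}\|\,d\mu_{z_0,j}=O(\log j)\quad\text{as }j\to\infty .
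\end{equation}

\smallskip
\noindent{\em Step 6: A variation with almost constant projection.}
Define holomorphic maps $b,c:\D\to\C^d$ by
\[
	b_i=\sqrt{\Lambda'}\,d\zeta(s_i)/z,\qquad zf'=\sqrt{\Lambda'}\sum_ic_is_i .
\]
By \eqref{eq:stability}, $\|\sum_ib_iv_i\|_2\le\|v\|_2$ for every $v\in(H^2)^d$, so $|b|\le1$ on $\D$. Moreover,
\begin{equation}\label{eq:c}
	\sum_ib_ic_i=h',\qquad |c|^2\le\|K^{-1}\|\Big(|h'|^2+\frac{\Lcal E_\alpha(\psi^-)(f')}{\Lambda'}\Big).
\end{equation}
By \eqref{eq:limits2} and \eqref{eq:Kinv0}, the integrals $\int\log^+|c|\,d\mu_0$ are bounded. Hence, a subsequence of the maps $c$ converges locally uniformly on $r''\D$ to a holomorphic map $c_\infty$. By \eqref{eq:limits2}, \eqref{eq:c}, and Fatou's lemma, the estimates \eqref{eq:Kinv0} and \eqref{eq:Kinvj} hold with $|c_\infty/h_\infty'|^2$ in place of $\|K^{-1}\|$.

A pole of $c_\infty/h'_\infty$ at $z_0$ would make the integrals in \eqref{eq:Kinvj} grow linearly in $j$. So this quotient is holomorphic on $r''\D$, and \eqref{eq:Kinv0} yields $|c_\infty(0)|\le\mathrm e^{C\sigma}|h_\infty'(0)|$. The identity in \eqref{eq:c} then gives $\liminf|b(0)|\ge\mathrm e^{-C\sigma}$. After a constant unitary change of the frame we have $b_1(0)=|b(0)|$. Since $|b_1|\le1$, for large $k$
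\begin{equation}\label{eq:b1}
	\int_\T|1-b_1|^2\le2-2b_1(0)\le C\sigma .
\end{equation}

\smallskip
\noindent{\em Step 7: Conclusion.}
The right derivative of $\lambda^8\int_\T p(u/\lambda)$ at the minimizing $\lambda$ is nonnegative. This says that
\begin{equation}\label{eq:psquare}
	\int_\T(p+p^2)\le4I,\qquad\text{where }I=\int_\T p .
\end{equation}
Let $\vartheta(z)=\frac18\sum_{j=1}^{16}(1-j/17)z^j$. Then $\vartheta(1)=1$, and on $\cD$ we have $|\vartheta(z)|\le|z|$ and, by positivity of the Fej\'er kernel, $\operatorname{Re}\vartheta\ge-1/16$. The section
\[
	s=\frac uz\cdot\frac{\vartheta(b_1)}{b_1}\,s_1\in\Hcal
\]
satisfies $\|s\|\le1$ and $\sqrt{\Lambda'}\,d\zeta(s)=u\,\vartheta(b_1)$. Hence
\[
	\sqrt{\Lambda'}\,\ell(s)=\lambda^8\int_\T(p+p^2)\vartheta(b_1)+o(1).
\]
By \eqref{eq:stability} and $\Gamma'(\wt J(u))\to1$, the left hand side has modulus at most $(M/\kappa)^{1/2}+o(1)$. Recall that $(M/\kappa)^{1/2}<J_0/8\le\lambda^8I/8$. Thus, for large $k$,
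\[
	\int_\T(p+p^2)\operatorname{Re}\vartheta(b_1)\le I/8 .
\]
Let $\mathsf m$ be the measure of the subset of $\T$ where $\operatorname{Re}\vartheta(b_1)<1/2$. By \eqref{eq:b1}, $\mathsf m\le C\sigma$. By \eqref{eq:psquare} and the Cauchy--Schwarz inequality, the integral of $p$ over this subset is at most $2\sqrt{\mathsf mI}$. Therefore
\[
	\frac I8\ge\frac12\big(I-2\sqrt{\mathsf mI}\big)-\frac{4I}{16}=\frac I4-\sqrt{\mathsf mI},
\]
which gives $I\le64\,\mathsf m\le C\sigma$.

Now $\|u\|_2^2\le\lambda^2I$ implies $\sigma\le C\lambda^2$ for large $k$. Combined with $\lambda^6\|u\|_2^2\le(2\eta)^8$, this yields $\sigma^5\le C\eta^8$. So $f_k$ satisfies the lemma for large $k$.
\end{proof}

\begin{corollary}\label{cor:extension}
There is $\eta_1>0$ such that the following holds for all $h_*\in\Fcal$. If $W^\circ$ has a holomorphic section over $h_*((1-\eta_1)\cD)$, then it has one over $h_*(r\cD)$ for every $r<1$.
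\end{corollary}

\begin{proof}
Suppose that there is a section over $h_*((1-\eta)\cD)$, with $\eta$ small. Its composition with $z\mapsto h_*((1-\eta)z)$ belongs to $\Scal$ and has $\|u\|_\infty\le C\eta$. Lemma \ref{lem:main} gives $f\in\Scal$ with $\|u\|_2\le C\eta^{8/5}$. On the circle $|z|=1-\eta/4$ we then have
\[
	|h-h_*|\le C\eta^{8/5-1/2}=C\eta^{11/10}.
\]
On the same circle, $|h_*-\zeta|\ge\eta/C$ for every $\zeta\in h_*((1-\eta/3)\D)$. If $\eta\le\eta_1$ with $\eta_1$ small, Rouch\'e's theorem shows that $h$ takes each such value exactly once inside the circle. Hence $f\circ h^{-1}$ is a section over a neighbourhood of $h_*((1-\eta/2)\cD)$. Now repeat the argument.
\end{proof}

\section{Proof of Theorems \ref{th:CY} and \ref{th:lifting}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:CY}]
By Section \ref{sec:cones}, it suffices to find a holomorphic section of $W^\circ\to U$ over $\cD$. Let $T$ be the union of the segments from $a_0$ to the points of $A$. A surjective submersion with connected fibres has a smooth section over such a tree, and we can take it holomorphic near $A$. By Mergelyan's theorem for sections of holomorphic submersions \cite[Sect.\ 3.8]{F}, it is a uniform limit of sections holomorphic on neighbourhoods of $T$. So there is a holomorphic section over a thin neighbourhood $U_0$ of $T$. We take $U_0$ starshaped about $a_0$, with a continuous radial function.

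Choose a disc $U_1$ with $\cD\subset U_1\Subset U$. Interpolating the radial functions linearly gives domains $U_t\supset A$ for $t\in[0,1]$. Let $\phi_t:\D\to U_t$ be the Riemann maps with $\phi_t(0)=a_0$ and $\phi_t'(0)>0$. They depend continuously on $t$ by Carath\'eodory's kernel theorem. For $r<1$ close to $1$, the maps $h_t(z)=\phi_t(rz)$ form a family $\Fcal$ as in Section \ref{sec:variational}, and $\cD\subset h_1(\D)$.

Call $t$ good if $W^\circ$ has a holomorphic section over every compact subset of $h_t(\D)$. Then $0$ is good. There is $t_0>0$ such that $h_{t'}((1-\eta_1)\cD)\subset h_t(\D)$ whenever $|t-t'|\le t_0$. By Corollary \ref{cor:extension}, if $t$ is good then so is every such $t'$. Hence $1$ is good.
\end{proof}

To prove Theorem \ref{th:lifting} we decompose $\pi$ in the manner of Campana \cite{Ca11}. The multiplicities at each stage are always computed from the original manifold $X$.

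\begin{lemma}\label{lem:tower}
Let $\pi:X\to Y$ be as in Theorem \ref{th:lifting}, and assume $(\mathrm M_n)$. Let $\mathbb K$ be a field with $\C(Y)\subsetneq\mathbb K\subset\C(X)$ which is algebraically closed in $\C(X)$. Then there are a $\Q$-factorial projective model $V'$ of $\mathbb K$, a divisor $\Delta'$ and a subvariety $Z'$ on it as in Theorem \ref{th:CY}, and a fibration $V'\to V''$ over $Y$ of Calabi--Yau type for $\Delta'$, such that every generic $(\Delta',Z')$-regular germ in $V'$ lifts to $X$.
\end{lemma}

\begin{proof}
By flattening and resolution \cite[Sect.\ 1]{Ca04}, there are a birational morphism $X'\to X$ from a projective manifold, a smooth projective model $V\to Y$ of $\mathbb K$, and a fibration $\varpi:X'\to V$ with the following two properties. The divisor $\Delta=\Delta_\varpi$ has simple normal crossing support, and every divisor of $X'$ whose image in $V$ has codimension at least two is contracted in $X$. In particular, $(V,\Delta)$ is klt.

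For general $y\in Y$, the restriction $X'_y\to V_y$ is a neat fibration with orbifold divisor $\Delta|_{V_y}$, and $0<\dim V_y\le n$. Since $X_y$ is special for very general $y$, the divisor $(K_V+\Delta)|_{V_y}$ is not big. We distinguish two cases.

\smallskip
\noindent{\em Case 1: $K_V+\Delta$ is not pseudoeffective over $Y$.} By \cite[Corollary 1.3.3]{BCHM}, a minimal model program for $(V,\Delta)$ over $Y$ ends with a Mori fibre space $(V',\Delta')\to V''$. Since $-(K_{V'}+\Delta')$ is relatively ample, Bertini's theorem gives an effective $B$ such that $(V',\Delta'+B)$ is klt and $K_{V'}+\Delta'+B\sim_\Q0$ over $V''$.

\smallskip
\noindent{\em Case 2: $K_V+\Delta$ is pseudoeffective over $Y$.} By $(\mathrm M_n)$, the very general fibre has a good minimal model. A klt pair, projective over $Y$, with this property has a good minimal model $(V',\Delta')$ over $Y$ \cite[Theorem 2.12]{HX}. Let $V'\to V''$ be the fibration defined by the relatively semiample divisor $K_{V'}+\Delta'$. This divisor is not big over $Y$, so $\dim V''<\dim V'$. We take $B=0$.

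\smallskip
In both cases $V'$ is $\Q$-factorial, $\Delta'$ is the pushforward of $\Delta$, and $V'\dashrightarrow V$ is an open embedding outside a subvariety $Z'$ of codimension at least two. Enlarging $Z'$, we can arrange that over every point of $V'\setminus Z'$ there is a point of $X'$ at which $\varpi$ has the local form
\[
	(z_1,z',z'')\longmapsto(z_1^m,z').
\]
Here $m=1$ off $\supp\Delta'$, while on a component $D$ of $\Delta'$ we have $m=m(D)$ and the first coordinate of the target defines $D$. A regular germ lifts by taking an $m$-th root of its first coordinate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lifting}]
Starting with $\mathbb K=\C(X)$ and applying Lemma \ref{lem:tower} repeatedly, we get fields
\[
	\C(Y)=\mathbb K_0\subsetneq\mathbb K_1\subsetneq\dots\subsetneq\mathbb K_s=\C(X),
\]
where each extension $\mathbb K_{i-1}\subset\mathbb K_i$ is realized by a fibration $V'\to V''$ as in the lemma. We construct inductively generic discs $g_i$ in models of $\mathbb K_i$ satisfying the following conditions.
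\begin{enumerate}[\rm (a$_{i}$)]
\item $g_i$ is a lift of $g$.
\item The germ of $g_i$ at every point of $\cD$ lifts to $X$.
\item At each $a\in A$, it has a lift which agrees with $\gamma_a$ to order $k$.
\end{enumerate}
The disc $g_0=g$ satisfies them by hypothesis.

Assume that $g_{i-1}$ is given, and regard it as a disc in $V''$. Let $A'$ be the union of $A$ and the finite set provided by Theorem \ref{th:CY} for $g_{i-1}$. By the inductive hypothesis and Lemma \ref{lem:germs} (b), at each $a\in A'$ there is a generic germ $\gamma_a'$ in $X$ which lifts $g_{i-1}$ and, if $a\in A$, agrees with $\gamma_a$ to order $k$.

Here and below, Lemma \ref{lem:germs} is applied on smooth models on which the rational maps become morphisms. This is legitimate because, under a rational map, any given jet of the image of a generic germ is determined by a sufficiently high jet of that germ.

The images of the $\gamma'_a$ in $V'$ are generic local lifts of $g_{i-1}$. Theorem \ref{th:CY} gives a generic lift $g_i:\cD\to V'$ of $g_{i-1}$ which agrees with them to an arbitrarily high order and is $(\Delta',Z')$-regular off $A'$. By Lemma \ref{lem:tower}, $g_i$ lifts locally to $X$ at every point outside $A'$. If the order is high enough, Lemma \ref{lem:germs} (c) shows that at each $a\in A'$ it has a lift which agrees with $\gamma'_a$ to order $k$. This completes the induction, and $f=g_s$ is the required disc.
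\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} A.~Alarc\'on and F.~Forstneri\v c. Oka-1 manifolds. arXiv:2303.15855.

\bibitem{ADGWX} S.~An, Y.-H.~Du, B.~Guo, P.-C.~Wang, and S.-Y.~Xie. Local characterizations of Oka manifolds. arXiv:2610.10475.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon, and J.~McKernan. Existence of minimal models for varieties of log general type. {\em J. Amer. Math. Soc.}, 23:405--468, 2010.

\bibitem{BP} J.~M.~Borwein and D.~Preiss. A smooth variational principle with applications to subdifferentiability and to differentiability of convex functions. {\em Trans. Amer. Math. Soc.}, 303:517--527, 1987.

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud. {\em N\'eron models}. Springer, Berlin, 1990.

\bibitem{BL} G.~T.~Buzzard and S.~S.~Y.~Lu. Algebraic surfaces holomorphically dominable by $\C^2$. {\em Invent. Math.}, 139:617--659, 2000.

\bibitem{Ca04} F.~Campana. Orbifolds, special varieties and classification theory. {\em Ann. Inst. Fourier}, 54:499--630, 2004.

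\bibitem{Ca11} F.~Campana. Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes. {\em J. Inst. Math. Jussieu}, 10:809--934, 2011.

\bibitem{CW} F.~Campana and J.~Winkelmann. Dense entire curves in rationally connected manifolds. {\em Algebr. Geom.}, 10:521--553, 2023.

\bibitem{De} M.~Demazure. Anneaux gradu\'es normaux. In {\em Introduction \`a la th\'eorie des singularit\'es, II}, pages 35--68. Hermann, Paris, 1988.

\bibitem{DGX1} Y.-H.~Du, B.~Guo, and S.-Y.~Xie. Algebraic approximation and Oka maps for rationally connected fibrations. arXiv:2609.11883.

\bibitem{DGX2} Y.-H.~Du, B.~Guo, and S.-Y.~Xie. Analytic construction of rational curves on Fano manifolds. arXiv:2609.11612.

\bibitem{F} F.~Forstneri\v c. {\em Stein manifolds and holomorphic mappings}. Second edition. Springer, Cham, 2017.

\bibitem{Ga} J.~B.~Garnett. {\em Bounded analytic functions}. Springer, New York, 2007.

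\bibitem{GHS} T.~Graber, J.~Harris, and J.~Starr. Families of rationally connected varieties. {\em J. Amer. Math. Soc.}, 16:57--67, 2003.

\bibitem{HX} C.~D.~Hacon and C.~Xu. Existence of log canonical closures. {\em Invent. Math.}, 192:161--195, 2013.

\bibitem{Iwai} M.~Iwai. An exposition of Kobayashi's canonical ampleness conjecture. arXiv:2611.35597.

\bibitem{KLV} L.~Kamenova, S.~Lu, and M.~Verbitsky. Kobayashi pseudometric on hyperk\"ahler manifolds. {\em J. Lond. Math. Soc. (2)}, 90:436--450, 2014.

\bibitem{KMM} S.~Keel, K.~Matsuki, and J.~McKernan. Log abundance theorem for threefolds. {\em Duke Math. J.}, 75:99--119, 1994.

\bibitem{OAIample} OpenAI. Canonical ampleness of compact hyperbolic K\"ahler manifolds. Preprint, September 2026.

\bibitem{OAIK3} OpenAI. Every complex K3 surface is Oka. Preprint, September 2026.

\bibitem{OAIab} OpenAI. Log abundance in characteristic zero. Preprint, September 2026.

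\bibitem{OAImm} OpenAI. Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs. Preprint, September 2026.

\bibitem{QT} X.~Qin and Y.~Tian. Hyperbolicity, canonical ampleness, and compact complex spaces of general type. arXiv:2611.41453.

\bibitem{WM} N.~Wiener and P.~Masani. The prediction theory of multivariate stochastic processes, I. {\em Acta Math.}, 98:111--150, 1957.

\bibitem{Yau} S.-T.~Yau. On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I. {\em Comm. Pure Appl. Math.}, 31:339--411, 1978.

\end{thebibliography}
\end{document}
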